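\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}
\newcommand{\one}{\mathbf{1}}

\title{Reconstruction of the characteristic polynomial\\ of graphs with large degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cvetkovi\'c asked in 1973 whether the characteristic polynomial $\phi^G$ of a graph on at least three vertices is determined by the polynomials $\phi^{G\setminus i}$ of its vertex-deleted subgraphs. We prove that the answer is yes for every graph whose minimum degree exceeds an absolute constant. More generally, it is yes whenever the maximum degree is large and few vertices have degree less than $12$. For almost all graphs we recover $\phi^G$ in polynomial time, with no information about complements. We also prove that $\phi^G \pmod 4$ is determined for every graph, which settles the case left open by Spier.
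\end{abstract}

\section{Introduction}\label{sec:intro}

Kelly and Ulam conjectured that a graph on at least three vertices is determined by its vertex-deleted subgraphs. This paper concerns a version of their conjecture for spectra, which goes back to Cvetkovi\'c in 1973 (see~\cite{GC}).

Let $G$ be a simple graph on $[n]$ with adjacency matrix $A$, and write $\phi^G(x)=\det(xI-A)$. The multiset $\{\phi^{G\setminus i}\}_{i\in[n]}$ is the \emph{polynomial deck} of $G$. We call $G$ \emph{polynomially reconstructible} if all graphs with this polynomial deck have characteristic polynomial $\phi^G$.

\begin{question}[Polynomial reconstruction problem]\label{q:prp}
Is every graph on $n\ge3$ vertices polynomially reconstructible?
\end{question}

Only the constant coefficient is in doubt, because of a classical identity.

\begin{theorem}[see~\cite{Godsil}]\label{thm:derivative}
Every graph $G$ satisfies $(\phi^G)'=\sum_{i}\phi^{G\setminus i}$.
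\end{theorem}

Positive answers are known for special families, among them regular graphs, trees~\cite{CL} and unicyclic graphs~\cite{SiSt}. Sciriha and Stani\'c~\cite{ScSt} survey the subject. Results for general graphs have needed more data. Tutte~\cite{Tutte} recovered $\phi^G$ from the graphs $G\setminus i$ themselves, and Hagos~\cite{Hagos} recovered it from the pairs $(\phi^{G\setminus i},\phi^{\overline G\setminus i})$, where $\overline G$ is the complement.

The closest earlier work is due to Spier~\cite{Spier}, whose congruences build on those of Ji, Tang, Wang and Zhang~\cite{JTWZ}. Let $W^G=(\one\ \ A\one\ \cdots\ A^{n-1}\one)$ be the walk matrix.

\begin{theorem}[Theorems 4, 9 and 12 in~\cite{Spier}]\label{thm:spier}
Let $G$ be a graph on $n\ge3$ vertices.
\begin{enumerate}
\item[(a)] The pair $(\phi^G,\phi^{\overline G})$ can be computed in polynomial time if, for each $i$, one is given $\phi^{G\setminus i}$ and the top $\lceil (n+4)/2\rceil$ coefficients of $\phi^{\overline G\setminus i}$.
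\item[(b)] If $n$ is even, or if $W^G$ has rank less than $\lceil n/2\rceil$ over $\mathbb F_2$, then the polynomial deck determines $\phi^G\pmod 4$.
\item[(c)] $\phi^G\pmod 4$ determines $\phi^{\overline G}\pmod 4$.
\end{enumerate}
\end{theorem}

Our main result shows that, under a mild condition on the degrees, the polynomial deck alone determines $\phi^G$ exactly.

\begin{theorem}\label{thm:main}
There is an absolute constant $C\ge12$ with the following property. Let $G$ be a graph on $n$ vertices with maximum degree $\Delta\ge C$. If at most $n/(C\log\Delta)$ vertices have degree less than $12$, then $G$ is polynomially reconstructible.
\end{theorem}

The hypothesis can be checked from the polynomial deck, which determines the degrees. Two special cases are worth stating.

\begin{corollary}\label{cor:main}
Every graph of minimum degree at least $C$ is polynomially reconstructible. For every function $p=p(n)$, the random graph $G(n,p)$ is polynomially reconstructible with probability tending to $1$.
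\end{corollary}

To our knowledge, Question~\ref{q:prp} had not been answered even for almost all graphs. The proof of Theorem~\ref{thm:main} is by contradiction, and we have not computed $C$. For typical graphs a separate argument gives an algorithm. It finds $\phi^G$ without any of the additional coefficients in Theorem~\ref{thm:spier}(a).

\begin{theorem}\label{thm:efficient}
There is a polynomial-time algorithm which, for almost all graphs $G$, computes $\phi^G$ from the polynomial deck of $G$.
\end{theorem}

Finally, we remove the hypothesis from Theorem~\ref{thm:spier}(b), solving a problem raised in~\cite{Spier}.

\begin{theorem}\label{thm:mod4}
For every graph $G$ on $n\ge3$ vertices, the polynomial deck determines $\phi^G\pmod4$ and $\phi^{\overline G}\pmod 4$.
\end{theorem}

The proof of Theorem~\ref{thm:main} starts from the classical fact that vertex-deleted polynomials give the squared entries of eigenvectors (compare~\cite{GM,Tutte}). In a counterexample pair with adjacency matrices $A$ and $B$, the Perron vector of one graph is then extremely close to being an eigenvector of the other. This forces the integer matrix $B-A$ to have a nonzero eigenvalue of size at most roughly $(2\mu)^{-n/2}$, where $\mu$ is the spectral radius. Hadamard's inequality gives a lower bound of the same order. We exclude the resulting near-equality by a second integrality argument, applied to a commutator.

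Section~\ref{sec:perron} contains the estimates just described, and Section~\ref{sec:large} completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Theorems~\ref{thm:efficient} and~\ref{thm:mod4} are proved in Sections~\ref{sec:efficient} and~\ref{sec:mod4}. Section~\ref{sec:questions} discusses what remains open.

\section{Perron vectors of a counterexample pair}\label{sec:perron}

In this section we show that a counterexample to Theorem~\ref{thm:main} would be nearly extremal for several inequalities at once.

We write $\|X\|$, $\|X\|_F$ and $\|X\|_1$ for the operator, Frobenius and trace norms of a matrix, and $X^+$ for its Moore--Penrose inverse. We write $\vol(X)$ for the product of the nonzero singular values of $X$. By the Cauchy--Binet formula, $\vol(X)^2$ is the sum of the squares of the minors of order $\rank X$. In particular, $\vol(X)\ge1$ if $X$ is an integer matrix. We also write $t_+=\max(t,0)$.

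Let $G$ and $H$ be a counterexample pair for Question~\ref{q:prp}, with adjacency matrices $A$ and $B$. By Theorem~\ref{thm:derivative}, we can label and order the graphs so that
\[
\phi^{G\setminus i}=\phi^{H\setminus i}=:\phi_i\quad(i\in[n]),\qquad \phi^G-\phi^H=c>0,
\]
where $c$ is a constant. The polynomial $\phi_i$ determines the number of edges of $G\setminus i$, and these numbers sum to $(n-2)|E(G)|$. Hence vertex $i$ has the same degree $d_i$ in both graphs. Let $\mu$ be the largest eigenvalue of $H$. Then
\begin{equation}\label{eq:degrees}
\sum_i d_i=\one^TB\one\le\mu n,\qquad \sum_i d_i^2=\|B\one\|^2\le\mu^2n .
\end{equation}

Since $\phi^G\ge c$ on $[\mu,\infty)$, the largest eigenvalue $\lambda$ of $G$ is less than $\mu$. By interlacing, $\phi_i(\mu)>0$ for all $i$. This implies the known fact that $H$ is connected, as otherwise some $H\setminus i$ would have $\mu$ as an eigenvalue. Define
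\[
y_i=\sqrt{\phi_i(\mu)/c},\qquad Y=\min_i y_i,\qquad M=B-A .
\]
Let $r=\rank M$, and let $\sigma_1\ge\dots\ge\sigma_r=\sigma$ be the nonzero singular values of $M$.

\begin{proposition}\label{prop:perron}
We have $By=\mu y$, and
\[
y^TMy\ge1,\qquad \|My\|\le \frac{2n}{Y},\qquad \sigma\le\frac{4n^2}{Y^2}.
\]
\end{proposition}

\begin{proof}
If $v$ is the unit Perron vector of $H$, then $\adj(\mu I-B)$ is a positive multiple of $vv^T$. Its diagonal entries are the $\phi_i(\mu)$, so $y$ is a multiple of $v$. Thus $By=\mu y$ and $My=(\mu I-A)y$.

The matrix $R=(\mu I-A)^{-1}$ is positive definite. Since $\phi^G(\mu)=c$, we have $R_{ii}=y_i^2$. Therefore
\[
y^TMy\ge(\mu-\lambda)\|y\|^2=(\mu-\lambda)\tr R\ge1 .
\]
Positive definiteness also gives $R_{ij}\le y_iy_j$, and so
\[
y_i(My)_i=\mu y_i^2-\sum_jA_{ij}y_iy_j\le\mu R_{ii}-\sum_jA_{ij}R_{ji}=1 .
\]
The $n$ numbers $y_i(My)_i$ are thus at most $1$ and have positive sum. Their absolute values therefore sum to at most $2n$, which gives $\|My\|\le 2n/Y$. Finally,
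\[
1\le y^TMy=(My)^TM^+(My)\le\|My\|^2/\sigma .\qedhere
\]
\end{proof}

To use this we need a lower bound on $Y$, that is, an upper bound on $c$ and a lower bound on $\phi_i(\mu)$. Put
\[
a=A/\sqrt{2\mu},\qquad b=B/\sqrt{2\mu},\qquad m=b-a .
\]
By~\eqref{eq:degrees}, $\|a\|_F^2=\|b\|_F^2\le n/2$. Since $(M^2)_{ii}\le2d_i$, we also have $\|m\|_F^2\le n$.

\begin{proposition}\label{prop:c}
If $\alpha_1,\dots,\alpha_n$ are the eigenvalues of $a$, or those of $b$, then
\[
\log c\le\frac n2\log\frac\mu2-\sum_j(|\alpha_j|-1)_+^2+\frac{2n}{\sqrt{2\mu}}+\log(8\mu^2).
\]
\end{proposition}

\begin{proof}
We treat $a$, the other case being the same. For $t\in[-1,1]$ let $\zeta=t\sqrt{2\mu}+\sqrt{-1}$. Each eigenvalue $\theta$ of $G$ or $H$ satisfies $1\le|\zeta-\theta|^2\le7\mu^2$. Let $\phi'$ be the common derivative of $\phi^G$ and $\phi^H$. The triangle inequality gives $|\phi'/\phi^G|(\zeta)\le n$, and taking imaginary parts gives $|\phi'/\phi^H|(\zeta)\ge n/(7\mu^2)$. Hence
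\begin{equation}\label{eq:zeta}
c\le|\phi^G(\zeta)|+|\phi^H(\zeta)|\le8\mu^2|\phi^G(\zeta)| .
\end{equation}

We use the logarithmic potential of the semicircle law (see~\cite{ST}),
\[
V(z)=\frac2\pi\int_{-1}^1\log|z-t|\,\sqrt{1-t^2}\,dt .
\]
It is $2$-Lipschitz on $\mathbb C$. It equals $\alpha^2-\frac12-\log2$ for $\alpha\in[-1,1]$, and $V'(\alpha)=2\alpha-2\sqrt{\alpha^2-1}$ for $\alpha>1$. Since $V$ is even, it follows that
\[
V(\alpha)\le\alpha^2-\tfrac12-\log2-(|\alpha|-1)_+^2\qquad(\alpha\in\mathbb R).
\]
Averaging the logarithm of~\eqref{eq:zeta} over the semicircle law gives
\[
\log c\le\log(8\mu^2)+\frac n2\log(2\mu)+\sum_jV(\alpha_j)+\frac{2n}{\sqrt{2\mu}} .
\]
The result follows from $\sum_j\alpha_j^2\le n/2$.
\end{proof}

Let $n_0$ be the number of vertices of degree less than $12$. If Theorem~\ref{thm:main} is false, there is a sequence of counterexample pairs along which $\Delta\to\infty$ and $n_0\log\Delta=o(n)$. Call this a \emph{bad sequence}. \emph{Until Theorem~\ref{thm:main} is proved we fix a bad sequence, and asymptotic notation refers to it.} Since $\sqrt\Delta\le\mu\le\Delta<n$, we have $\mu\to\infty$ and $n_0\log\mu=o(n)$, and fixed powers of $n$ and $\mu$ are $e^{o(n)}$.

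Let $D=(\log\mu)^2$, and let $n_1$ be the number of vertices of degree at most $D$.

\begin{proposition}\label{prop:cards}
Uniformly in $i$,
\[
\log\phi_i(\mu)\ge n\log\mu-\tfrac{120}{247}\,n_1\log\mu-o(n).
\]
\end{proposition}

\begin{proof}
We work in $H$, and write $N[\cdot]$ for closed neighbourhoods. The equation $By=\mu y$ shows that $y_k\ge y_j/\mu$ whenever $j$ and $k$ are adjacent.

We first grow a connected set $Z$ by a standard greedy procedure, starting from $Z=\{i\}$. While some vertex is at distance $60$ from $Z$, choose a path $v_0v_1\cdots v_{60}$ with $v_k$ at distance $k$ from $Z$, and add it to $Z$. The $19$ sets $N[v_6],N[v_9],\dots,N[v_{60}]$ are pairwise disjoint and lie at distance at least $5$ from the old set $Z$. There are three kinds of step.
\begin{itemize}
\item One of these sets contains a vertex of degree greater than $D$. We add one such vertex to $Z$ as well. Then $N[Z]$ grows by more than $D$, so there are at most $n/D$ such steps.
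\item Otherwise, if one of $v_6,\dots,v_{60}$ has degree less than $12$, that vertex has just entered $Z$. There are at most $n_0$ such steps.
\item In the remaining case $N[Z]$ gains at least $19\cdot13=247$ vertices of degree at most $D$. There are at most $n_1/247$ such steps.
\end{itemize}
At the end every vertex is within distance $60$ of $Z$, and
\begin{equation}\label{eq:Z}
|Z|\le1+\frac{61n}{D}+60n_0+\frac{60}{247}n_1 .
\end{equation}

Next let $S$ be a nonempty set of vertices, and let $j\notin S$ have a neighbour in $S$. The matrix $R^S=(\mu I-B[V\setminus S])^{-1}$ has nonnegative entries, where $V=[n]$. The eigenvalue equation says that the restriction of $y$ to $V\setminus S$ is $R^Sf$, where $f_k=\sum_{l\in S}B_{kl}y_l\geq 0$. So $y_j\ge R^S_{jj}f_j\ge R^S_{jj}\,y_j/\mu$, which means that
\[
\phi^{H\setminus(S\cup\{j\})}(\mu)\big/\phi^{H\setminus S}(\mu)=R^S_{jj}\le\mu .
\]
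Since $Z$ is connected, we can delete its vertices one at a time to obtain
\begin{equation}\label{eq:peel}
\phi_i(\mu)\ge\mu^{-|Z|}\,\phi^{H\setminus Z}(\mu).
\end{equation}

Consider now the Markov chain with transition probabilities $B_{jk}y_k/(\mu y_j)$. The nonzero ones are at least $\mu^{-2}$. From any vertex, the chain therefore visits $Z$ within $60$ steps with probability at least $\mu^{-120}$. The restriction of its transition matrix to $V\setminus Z$ is similar to $B[V\setminus Z]/\mu$. Hence the eigenvalues $s_j$ of the latter matrix satisfy $s_j^{60}\le1-\mu^{-120}$, and so $1-s_j\ge e^{-\Lambda}$ with $\Lambda=\log(60\mu^{120})$.

Considering $s_j\le\frac12$ and $s_j>\frac12$ separately, we get $\log(1-s_j)\ge-s_j-4\Lambda s_j^2$. We have $\sum s_j=0$, and $\sum s_j^2\le n/\mu$ by~\eqref{eq:degrees}. Thus
\[
\log\phi^{H\setminus Z}(\mu)\ge(n-|Z|)\log\mu-4\Lambda n/\mu .
\]
Combining this with~\eqref{eq:peel} and~\eqref{eq:Z} proves the proposition.
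\end{proof}

We can now compare these bounds with $\vol(M)\ge1$. Write $m_j=\sigma_j/\sqrt{2\mu}$.

\begin{proposition}\label{prop:tight}
Along a bad sequence the following hold.
\begin{enumerate}
\item[(i)] $c=(\mu/2)^{n/2}e^{o(n)}$, $\ \vol(M)=e^{o(n)}$, $\ Y^2\ge(2\mu)^{n/2}e^{-o(n)}$ and $\sigma Y^2\ge e^{-o(n)}$.
\item[(ii)] $\sum_j(|\alpha_j|-1)_+^2=o(n)$, for the eigenvalues $\alpha_j$ of either $a$ or $b$.
\item[(iii)] $(n-r)\log\mu$, $\ \sum_{j<r}(m_j-1)^2$ and $\sum_{j<r}|\log m_j|$ are all $o(n)$.
\item[(iv)] $\sum_i|d_i/\mu-1|=o(n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi=\sigma_1\cdots\sigma_{r-1}$, and set
\[
\xi=\log c-\frac n2\log\frac\mu2,\qquad \eta=\log\Pi-\frac n2\log(2\mu).
\]
Proposition~\ref{prop:c} gives $\xi\le o(n)$. Hadamard's inequality gives
\[
\Pi^2\le\det(I+M^2)\le\prod_i(1+2d_i).
\]
For $d_i\le D$ we use $\log(1+2d_i)=o(\log\mu)$. For the other vertices we use $\log(1+2d_i)\le\log(2\mu)+\frac{1+2d_i}{2\mu}-1$. With~\eqref{eq:degrees}, this yields
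\[
\eta\le-\bigl(\tfrac12-o(1)\bigr)n_1\log\mu+o(n).
\]
On the other hand, $1\le\vol(M)=\Pi\sigma\le4n^2\,\Pi\, c/\min_i\phi_i(\mu)$ by Proposition~\ref{prop:perron}. So Proposition~\ref{prop:cards} gives
\[
0\le\log\vol(M)\le\xi+\eta+\tfrac{120}{247}\,n_1\log\mu+o(n).
\]
Since $\frac{120}{247}<\frac12$, each of $n_1\log\mu$, $\xi$, $\eta$ and $\log\vol(M)$ is $o(n)$. Part (i) now follows from Proposition~\ref{prop:cards} and $\sigma\ge1/\Pi$. Part (ii) follows from Proposition~\ref{prop:c}.

As $\eta=o(n)$, we have $\sum_{j<r}\log m_j^2=(n-r+1)\log(2\mu)+o(n)$. Together with $\sum_j m_j^2\le n$, this gives
\[
\sum_{j<r}\Bigl[(m_j-1)^2+2(m_j-1-\log m_j)\Bigr]+(n-r+1)\bigl(\log(2\mu)-1\bigr)\le o(n).
\]
All terms on the left are nonnegative, and $|\log t|\le|t-1|+(t-1-\log t)$ for $t>0$. Part (iii) follows, using the Cauchy--Schwarz inequality.

By (iii), $\sum_id_i\ge\frac12\|M\|_F^2\ge(1-o(1))\mu n$. Then~\eqref{eq:degrees} gives $\sum_i(d_i/\mu-1)^2=o(n)$, which implies (iv).
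\end{proof}

\section{Reconstruction for large degrees}\label{sec:large}

In this section we show that the conclusions of Proposition~\ref{prop:tight} cannot all hold. We first collect some tools.

For a real matrix $X$ with singular values $\sigma_j(X)$, let
\[
\ell(X)=\sum_j\log\bigl(1+\sigma_j(X)\bigr).
\]
The inequalities of Rotfel'd and Horn (see~\cite{Bhatia}) give, respectively,
\[
\ell(X+X')\le\ell(X)+\ell(X'),\qquad \ell(XX')\le\ell(X)+\ell(X').
\]
Passing to a submatrix, or multiplying by a matrix of norm at most $1$, does not increase $\ell$. For $n\times n$ matrices we also have $\ell(X)\le\sqrt n\,\|X\|_F$ and $\ell(X)\le\rank(X)\log(1+\|X\|)$.

For a rational matrix $X$, let $\den(X)$ be the least common denominator of all its minors. Then $\vol(X)\ge1/\den(X)$. Expanding minors shows that both $\den(X+X')$ and $\den(XX')$ divide $\den(X)\den(X')$. The next lemma can also be read off from known formulas for the minors of $X^+$~\cite{MB}.

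\begin{lemma}\label{lem:pseudo}
Every rational matrix $X$ satisfies $\den(X^+)\le\den(X)^2\vol(X)^2$.
\end{lemma}

\begin{proof}
Let $h=\den(X)$, so that $h^2\vol(X)^2$ is a positive integer. Put
\[
T=\begin{pmatrix}\varepsilon I&X\\X^T&-\varepsilon I\end{pmatrix}.
\]
The lower left block of $T^{-1}$ is $(\varepsilon^2I+X^TX)^{-1}X^T$, which tends to $X^+$ as $\varepsilon\to0$. Every minor of $T$ lies in $h^{-2}\mathbb Z[\varepsilon]$, and the lowest nonzero coefficient of $\det T$ is $\pm\vol(X)^2$. By Jacobi's identity, each minor of $T^{-1}$ is, up to sign, a minor of $T$ divided by $\det T$. If such a quotient has a finite limit at $\varepsilon=0$, the limit is an integer multiple of $1/(h^2\vol(X)^2)$.
\end{proof}

An integer matrix $E$ satisfies $\sum E_{ij}^2\le\sum E_{ij}^4$. We need a robust form of this inequality.

\begin{lemma}\label{lem:integral}
Let $Q$ be a rational $n\times n$ matrix and $E$ a real one with $\|E\|\le2$. Let $L=\log\den(Q)+\ell(Q-E)$. Then, for $0<p\le1$,
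\[
\sum_{i,j}E_{ij}^2\le\sum_{i,j}E_{ij}^4+O\bigl(pn+p^{-2}L\bigr),
\]
where the implied constant is absolute.
\end{lemma}

\begin{proof}
Let $g(t)=\bar t^{\,4}-\bar t^{\,2}$, where $\bar t=\min(t,2)$. Then $g(0)=0$, and $g(t)\ge2\log\bar t$ for $t>0$. Let $Q'$ and $E'$ be the submatrices of $Q$ and $E$ on rows $I$ and columns $J$. We have $\vol(Q')\ge1/\den(Q)$ and $\sigma_j(Q')\le2+\sigma_j(Q'-E')$. Therefore
\[
\sum_jg(\sigma_j(Q'))\ge2\log\vol(Q')-2\ell(Q'-E')\ge-2L .
\]

Separating the singular values greater than $1$ from the others, write $Q'-E'=X_1+X_2$ with $\rank X_1\le L/\log2$ and $\|X_2\|_1\le L/\log2$. Adding $X_1$ to a matrix changes the number of singular values above any threshold by at most $\rank X_1$. By Mirsky's inequality~\cite{Bhatia}, adding $X_2$ moves the singular values by at most $\|X_2\|_1$ in total. Since $g$ is Lipschitz and has bounded variation, we conclude that
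\begin{equation}\label{eq:sub}
\tr\bigl((E'E'^T)^2\bigr)-\tr(E'E'^T)=\sum_jg(\sigma_j(E'))\ge-O(L).
\end{equation}

Now put each row in $I$, and each column in $J$, independently with probability $p$. The expectation of $\tr(E'E'^T)$ is $p^2\sum E_{ij}^2$. Define
\[
T_0=\sum_{i,j} E_{ij}^4,\quad T_1=\sum_i\Bigl(\sum_jE_{ij}^2\Bigr)^2,\quad T_2=\sum_j\Bigl(\sum_iE_{ij}^2\Bigr)^2,\quad T_3=\tr\bigl((EE^T)^2\bigr).
\]
Each of these lies in $[0,16n]$. Sorting the terms of $\tr((E'E'^T)^2)$ by which indices coincide, we find that its expectation is
\[
p^2T_0+p^3(T_1+T_2-2T_0)+p^4(T_3-T_1-T_2+T_0)=p^2T_0+O(p^3n).
\]
Take expectations in~\eqref{eq:sub} and divide by $p^2$.
\end{proof}

We return to the bad sequence. Let $\hat a$ be obtained from $a$ by replacing each eigenvalue with the nearest point of $[-1,1]$. Let $u$ be obtained from $m$ by replacing each eigenvalue with its sign, where the sign of $0$ is taken to be $1$. Then $\|\hat a\|\le1$ and $u^2=I$. Since $\sigma\le4n^2/Y^2\to0$, Proposition~\ref{prop:tight} gives
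\begin{equation}\label{eq:close}
\|a-\hat a\|_F=o(\sqrt n),\qquad\|m-u\|_F=o(\sqrt n).
\end{equation}
Write $[X,X']=XX'-X'X$, and set $E=[\hat a,u]$, so that $\|E\|\le2$.

\begin{proposition}\label{prop:commute}
Along a bad sequence, $\|E\|_F=o(\sqrt n)$.
\end{proposition}

\begin{proof}
Let $P$ be the orthogonal projection onto $(\ker M+A\ker M)^\perp$, and put
\[
Q=P[A,M^+]P .
\]
We will apply Lemma~\ref{lem:integral} to $Q$ and $E$.

\smallskip\noindent\emph{Step 1: $\log\den(Q)=o(n)$.}
By Lemma~\ref{lem:pseudo} and Proposition~\ref{prop:tight}(i), $\den(M^+)=e^{o(n)}$. The same then holds for the projection $P_0=I-MM^+$ onto $\ker M$, and for the $n\times2n$ matrix $X=(P_0\ \ AP_0)$. The matrix $X$ has rank at most $2(n-r)$ and norm at most $1+\mu$. So $\vol(X)\le e^{o(n)}$ by Proposition~\ref{prop:tight}(iii). As $P=I-XX^+$, Lemma~\ref{lem:pseudo} gives $\den(P)=e^{o(n)}$, and the claim follows.

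\smallskip\noindent\emph{Step 2: the smallest nonzero eigenvalue of $M$.}
Let $z$ be a unit eigenvector of $M$ with eigenvalue $\tau=\pm\sigma$, and let $N=M^+-\tau^{-1}zz^T$. By Proposition~\ref{prop:tight}(iii), $\|N\|=1/\sigma_{r-1}\le e^{o(n)}$. Put $w=My=(\mu I-A)y$, so that $\|w\|\le2n/Y$. Then
\[
1\le w^TM^+w=\tau^{-1}(z^Tw)^2+w^TNw .
\]
The last term tends to $0$, by the lower bound on $Y$. Hence $(z^Tw)^2\ge\sigma/2$ eventually.

The vector $y-M^+w=y-\tau^{-1}(z^Tw)z-Nw$ lies in $\ker M$, so it is annihilated by $P(\mu I-A)$. That is,
\[
\tau^{-1}(z^Tw)\,P(\mu I-A)z=Pw-P(\mu I-A)Nw .
\]
The right side has norm at most $e^{o(n)}/Y$. By Proposition~\ref{prop:tight}(i),
\[
\sigma^{-1}\|P(\mu I-A)z\|\le\frac{e^{o(n)}}{Y\sqrt\sigma}\le e^{o(n)} .
\]
Since $[A,zz^T]=[A-\mu I,zz^T]$, the matrix $\tau^{-1}P[A,zz^T]P$ has norm at most $e^{o(n)}$. Its rank is at most $2$, so
\begin{equation}\label{eq:ranktwo}
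\ell\bigl(\tau^{-1}P[A,zz^T]P\bigr)=o(n).
\end{equation}

\smallskip\noindent\emph{Step 3: $\ell(Q-E)=o(n)$.}
Let $F=\sqrt{2\mu}\,N-u$. Its singular values are $|m_j^{-1}-1|$ for $j<r$, together with $n-r+1$ ones. Since $\log(1+|t^{-1}-1|)\le|\log t|$, Proposition~\ref{prop:tight}(iii) gives $\ell(F)=o(n)$. By~\eqref{eq:close}, also $\ell(a-\hat a)=o(n)$. Now $[A,N]=[a,u+F]$, and so
\[
Q-E=(PEP-E)+P\bigl([a-\hat a,u]+[\hat a,F]+[a-\hat a,F]\bigr)P+\tau^{-1}P[A,zz^T]P .
\]
The first term has norm at most $4$ and rank at most $4(n-r)=o(n)$. The value of $\ell$ on the second term is at most $4\ell(a-\hat a)+4\ell(F)=o(n)$. The third is covered by~\eqref{eq:ranktwo}. This proves the claim.

Applying Lemma~\ref{lem:integral}, with $p$ tending to $0$ slowly enough, we obtain
\begin{equation}\label{eq:two-four}
\sum E_{ij}^2\le\sum E_{ij}^4+o(n).
\end{equation}

\smallskip\noindent\emph{Step 4: an inequality in the other direction.}
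The entries $(AB)_{ij}$ and $(BA)_{ij}$ both lie in $[0,d_i]$. So the entries of $K=[a,m]=(AB-BA)/(2\mu)$ satisfy $|K_{ij}|\le d_i/(2\mu)$. By~\eqref{eq:close} and the inequality $\|XX'\|_1\le\|X\|_F\|X'\|_F$,
\[
\|K-E\|_1=\bigl\|[a-\hat a,m]+[\hat a,m-u]\bigr\|_1=o(n).
\]
The matrix with entries $E_{ij}^3$ has operator norm at most $\|E\|^3\le 8$, by Schur's inequality for entrywise products. Also $\sum_j|E_{ij}|^3\le8$ for each $i$. Using Proposition~\ref{prop:tight}(iv), we get
\[
\sum E_{ij}^4=\sum K_{ij}E_{ij}^3+o(n)\le\frac12\sum|E_{ij}|^3+o(n)\le\frac14\sum\bigl(E_{ij}^2+E_{ij}^4\bigr)+o(n).
\]
Thus $3\sum E_{ij}^4\le\sum E_{ij}^2+o(n)$. Together with~\eqref{eq:two-four}, this gives $\sum E_{ij}^2=o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a bad sequence exists. The symmetric matrix $a_0=\frac12(\hat a+u\hat au)$ commutes with $u$ and has norm at most $1$. Moreover $\hat a-a_0=\frac12Eu$. Put $b_0=a_0+u$. By Proposition~\ref{prop:commute} and~\eqref{eq:close},
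\begin{equation}\label{eq:approx}
\|a-a_0\|_F=o(\sqrt n),\qquad\|b-b_0\|_F=o(\sqrt n).
\end{equation}
In a common eigenbasis, write the eigenvalues of $u$, $a_0$ and $b_0$ as
\[
\epsilon_j,\qquad-\epsilon_js_j,\qquad\epsilon_j(1-s_j),\qquad\text{where }\epsilon_j=\pm1\text{ and }|s_j|\le1 .
\]
By the Hoffman--Wielandt inequality and~\eqref{eq:approx}, the ordered eigenvalues of $a_0$ and $b_0$ differ from those of $a$ and $b$ by amounts whose squares sum to $o(n)$.

Proposition~\ref{prop:tight}(ii), applied to $b$, therefore gives $\sum_j(-s_j)_+^2=o(n)$. Hence the negative terms of $\sum_js_j(1-s_j)$ contribute $o(n)$. Since $A$ and $B$ have nonnegative entries,
\[
\sum_js_j(1-s_j)=-\tr(a_0b_0)=-\tr(ab)+o(n)\le o(n).
\]
It follows that $\sum_j|s_j(1-s_j)|=o(n)$. So all but $o(n)$ of the $s_j$ lie within $1/100$ of $0$ or of $1$.

Both $\sum s_j^2=\|a_0\|_F^2$ and $\sum(1-s_j)^2=\|b_0\|_F^2$ are at most $n/2+o(n)$. So eventually each of the two possibilities occurs for at least $n/3$ indices. Consequently each of $a$ and $b$ has at least $n/4$ eigenvalues of absolute value at most $1/50$.

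Bounding every other eigenvalue by $|\alpha|\le e^{\alpha^2/2}$, we see that $|\det a|$ and $|\det b|$ are at most $(e/50)^{n/4}$. Evaluating $c=\phi^G-\phi^H$ at $0$ now gives
\[
c\le|\det A|+|\det B|\le2(2\mu)^{n/2}\Bigl(\frac e{50}\Bigr)^{n/4}=2\Bigl(\frac\mu2\Bigr)^{n/2}\Bigl(\frac{16e}{50}\Bigr)^{n/4}.
\]
Since $16e<50$, this contradicts Proposition~\ref{prop:tight}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first statement is immediate. If $p\le0.9\log n/n$, then with high probability $G(n,p)$ has an isolated vertex $i$. The polynomial deck shows that $d_i=0$, and then $\phi^G=x\phi^{G\setminus i}$. For larger $p$, a given vertex has degree less than $12$ with probability at most $n^{-0.9+o(1)}$. With high probability there are then at most $\sqrt n$ such vertices and $\Delta\ge C$, so Theorem~\ref{thm:main} applies.
\end{proof}

\section{Efficient reconstruction}\label{sec:efficient}

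In this section we prove Theorem~\ref{thm:efficient}. Write $\phi_i=\phi^{G\setminus i}$, and let $\lambda=\theta_1\ge\dots\ge\theta_n$ be the eigenvalues of $G$. For almost all graphs,
\begin{equation}\label{eq:typical}
\max_i|d_i-n/2|=o(n),\qquad\max_{k\ge2}|\theta_k|=o(n),
\end{equation}
by Chernoff's bound and~\cite{FK}. We assume this, and locate $\lambda$ as a zero of
\[
\Phi(t)=\sum_i(t-d_i)\sqrt{\phi_i(t)},
\]
a function that depends only on the polynomial deck.

\begin{proposition}\label{prop:sign}
Assume~\eqref{eq:typical}, with $n$ large. If $0<|t-\lambda|\le2/n$, then $\Phi(t)$ is real and $\Phi(t)/(t-\lambda)\ge1$.
\end{proposition}

\begin{proof}
Let $v=v^{(1)},\dots,v^{(n)}$ be orthonormal eigenvectors, with $v$ positive. By~\eqref{eq:typical}, $\lambda\sim n/2$ and $\one^TA\one\sim n^2/2$, which forces $\|v-n^{-1/2}\one\|=o(1)$. The equation $\lambda v=Av$ then gives $v_i\sim n^{-1/2}$, uniformly in $i$. Put $\varepsilon=t-\lambda$. The spectral decomposition gives
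\[
\phi_i(t)=g(t)\bigl(v_i^2+\varepsilon S_i\bigr),\qquad g(t)=\prod_{k\ge2}(t-\theta_k),\qquad S_i=\sum_{k\ge2}\frac{(v_i^{(k)})^2}{t-\theta_k}.
\]
Expand $(t-\theta_k)^{-1}=t^{-1}+\theta_kt^{-2}+O(\theta_k^2n^{-3})$. Since $A_{ii}=0$ and $(A^2)_{ii}=d_i$, we get $S_i=\lambda^{-1}+O(n^{-2})$. Therefore
\[
\sqrt{v_i^2+\varepsilon S_i}=v_i+\frac{\varepsilon}{2\lambda v_i}+O\bigl(|\varepsilon|n^{-3/2}\bigr).
\]
We have $\sum_i(\lambda-d_i)v_i=0$ and $\sum_i|\lambda-d_i|=o(n^2)$, so
\[
\frac{\Phi(t)}{\varepsilon\sqrt{g(t)}}=\sum_iv_i+\frac1{2\lambda}\sum_i\frac{\lambda-d_i}{v_i}+o(\sqrt n).
\]
The first sum is $(1+o(1))\sqrt n$. By the eigenvalue equation, the second sum equals
\[
\sum_{ij\in E(G)}(v_j-v_i)\bigl(v_i^{-2}-v_j^{-2}\bigr)\ge0 .
\]
As $g(t)\ge1$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:efficient}]
From the polynomial deck we compute the degrees and, by Theorem~\ref{thm:derivative}, the polynomial $\psi=\phi^G-\phi^G(0)$. Hadamard's inequality gives $|\phi^G(0)|\le n^{n/2}$, while $g(t)\ge(n/3)^{n-1}$ for $t\ge\lambda-1$. Hence $\psi$ is negative at $\lambda-\frac1{2n}$ and positive on $[\lambda+\frac1{2n},\infty)$. By approximating the largest real zero of $\psi$, we find a rational $t_0$ with $|t_0-\lambda|\le1/n$.

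Now apply bisection to $[t_0-1/n,t_0+1/n]$, evaluating $\Phi$ with error at most $n^{-3n}$. By Proposition~\ref{prop:sign}, each evaluation either reveals the sign of $t-\lambda$ or shows that $|t-\lambda|\le2n^{-3n}$. After $O(n\log n)$ steps we have a point $t$ with the latter property. Since $|\psi'|\le n(2n)^{n-1}$ on the interval, $\phi^G(0)=-\psi(\lambda)$ is the integer nearest to $-\psi(t)$. All numbers involved have polynomially many bits.
\end{proof}

\section{Reconstruction modulo 4}\label{sec:mod4}

In this section we prove Theorem~\ref{thm:mod4}. Let $n\ge3$ be odd, and let $\equiv$ denote congruence modulo $2$ unless another modulus is shown. An alternating matrix of odd order is singular over $\mathbb F_2$. So $\phi^G$ modulo $2$ contains only odd powers of $x$, and $\phi_i=\phi^{G\setminus i}$ only even ones. We can therefore write
\[
\phi^G\equiv x\chi^2,\qquad\phi_i\equiv\chi_i^2,
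\]
with $\chi,\chi_i\in\mathbb Z[x]$ monic of degree $(n-1)/2$. Let $\Psi^G=\adj(xI-A)$. Put $\phi^G_{ij}=\phi^{G\setminus\{i,j\}}$ for $i\ne j$, and $\phi_{ii}^G=0$. Jacobi's identity states that
\begin{equation}\label{eq:jacobi}
(\Psi^G_{ij})^2=\phi_i\phi_j-\phi^G\phi^G_{ij}.
\end{equation}

\begin{lemma}\label{lem:mod2}
For every $i$, we have $(\Psi^G\one)_i\equiv\chi\chi_i$ and $\sum_jd_j\phi^G_{ij}\equiv x(\phi_i+\chi^2)$.
\end{lemma}

\begin{proof}
Drop the superscript $G$. Summing~\eqref{eq:jacobi} over $j$ and using Theorem~\ref{thm:derivative} gives
\[
(\Psi\one)_i^2\equiv\phi_i\phi'-\phi\phi_i'\equiv\chi_i^2\chi^2 .
\]
This proves the first claim. Let $d=A\one$. Since $\Psi A=x\Psi-\phi I$, we obtain $(\Psi d)_i\equiv x\chi(\chi_i+\chi)$. By the symmetry of $\Psi$, we also obtain
\[
\chi\sum_jd_j\chi_j\equiv\one^T\Psi d\equiv x\tr\Psi-n\phi\equiv x\phi'-\phi\equiv0 .
\]
Hence $\sum_jd_j\phi_j\equiv0$. Multiplying~\eqref{eq:jacobi} by $d_j$ and summing over $j$ now gives $(\Psi d)_i^2\equiv\phi\sum_jd_j\phi_{ij}$. Dividing by $x\chi^2$ proves the second claim.
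\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod4}]
By Theorem~\ref{thm:spier}(c), it suffices to treat $\phi^G$. Suppose that $\phi^{G\setminus i}=\phi^{H\setminus i}$ for all $i$, and that $c=\phi^G-\phi^H$ is not divisible by $4$. By Theorem~\ref{thm:spier}(b), $n$ is odd. Both constant coefficients are then even, so $c/2$ is an odd integer, and the same $\chi$ serves for $G$ and $H$. Put $\delta_{ij}=\phi^H_{ij}-\phi^G_{ij}$. By~\eqref{eq:jacobi},
\begin{equation}\label{eq:difference}
(\Psi^G_{ij}-\Psi^H_{ij})(\Psi^G_{ij}+\Psi^H_{ij})=\phi^G\delta_{ij}-c\,\phi^H_{ij}.
\end{equation}
Modulo $2$ this reads $(\Psi^G_{ij}-\Psi^H_{ij})^2\equiv x\chi^2\delta_{ij}$. So both factors on the left of~\eqref{eq:difference} lie in the ideal $(2,x\chi)$ of $\mathbb Z[x]$, and their product lies in $(4,x\chi)$.

Write $\phi^G=x\chi^2+2\rho$. Since $x\chi$ is monic, we may reduce~\eqref{eq:difference} modulo $x\chi$ and divide by $2$. This gives
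\[
\phi^H_{ij}\equiv\rho\,\delta_{ij}\pmod{(2,x\chi)} .
\]
Multiply by $d_j$ and sum over $j$. By Lemma~\ref{lem:mod2}, applied to both graphs, the right side vanishes and the left side becomes $x(\phi_i+\chi^2)$. Thus $\chi$ divides $\chi_i^2$ in $\mathbb F_2[x]$, for every $i$.

Let $f$ be an irreducible factor of $\chi$ over $\mathbb F_2$. It exists because $n\ge3$, and it divides every $\chi_i$. By Lemma~\ref{lem:mod2},
\[
\sum_{k\ge0}\frac{(A^k\one)_i}{x^{k+1}}=\frac{(\Psi^G\one)_i}{\phi^G}\equiv\frac{\chi_i/f}{x\chi/f}.
\]
So the vectors $A^k\one$ satisfy a linear recurrence over $\mathbb F_2$ of order $\deg(x\chi/f)\le(n-1)/2$. Hence $W^G$ has rank less than $\lceil n/2\rceil$ over $\mathbb F_2$, and the same holds for $W^H$. Theorem~\ref{thm:spier}(b) now shows that $4$ divides $c$, a contradiction.
\end{proof}

\section{Remaining questions}\label{sec:questions}

We have not settled Question~\ref{q:prp} in full. By Theorem~\ref{thm:main}, any counterexample has maximum degree less than $C$, or has more than $n/(C\log\Delta)$ vertices of degree at most $11$. In the first case the error terms in Section~\ref{sec:perron} need not be $o(n)$. In the second, long thin parts of the graph can make $\phi_i(\mu)$ too small for our argument.

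\begin{question}
Is every graph of sufficiently large average degree polynomially reconstructible? Is every graph of minimum degree at least $3$?
\end{question}

One may also ask for the graph itself. Suppose that $G$ satisfies the hypotheses of Theorem~\ref{thm:main} and that $\phi^G$ is irreducible. A graph with the same polynomial deck is then cospectral with $G$ and, suitably labelled, has the same Perron vector. Taking Galois conjugates, in the spirit of Tutte~\cite{Tutte}, shows that the two adjacency matrices are equal.

\begin{question}
Are almost all graphs determined up to isomorphism by their polynomial deck?
\end{question}

The corresponding statement with the pair $(\phi^G,\phi^{\overline G})$ in place of the polynomial deck is the main result of a recent preprint of Xiang~\cite{Xiang}.

\begin{thebibliography}{99}
\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.
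\bibitem{CL} D. Cvetkovi\'c and M. Lepovi\'c, Seeking counterexamples to the reconstruction conjecture for the characteristic polynomial of graphs and a positive result, \emph{Bull. Cl. Sci. Math. Nat. Sci. Math.} 23 (1998).
\bibitem{FK} Z. F\"uredi and J. Koml\'os, The eigenvalues of random symmetric matrices, \emph{Combinatorica} 1 (1981).
\bibitem{Godsil} C. D. Godsil, \emph{Algebraic Combinatorics}, Chapman and Hall, 1993.
\bibitem{GM} C. D. Godsil and B. D. McKay, Spectral conditions for the reconstructibility of a graph, \emph{J. Combin. Theory Ser. B} 30 (1981).
\bibitem{GC} I. Gutman and D. Cvetkovi\'c, The reconstruction problem for characteristic polynomials of graphs, \emph{Univ. Beograd. Publ. Elektrotehn. Fak. Ser. Mat. Fiz.} 498--541 (1975).
\bibitem{Hagos} E. M. Hagos, The characteristic polynomial of a graph is reconstructible from the characteristic polynomials of its vertex-deleted subgraphs and their complements, \emph{Electron. J. Combin.} 7 (2000).
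\bibitem{JTWZ} Y. Ji, Q. Tang, W. Wang and H. Zhang, New arithmetic invariants for cospectral graphs, arXiv:2411.01551.
\bibitem{MB} J. Miao and A. Ben-Israel, Minors of the Moore--Penrose inverse, \emph{Linear Algebra Appl.} 195 (1993).
\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.
\bibitem{ScSt} I. Sciriha and Z. Stani\'c, The polynomial reconstruction problem: the first 50 years, \emph{Discrete Math.} 346 (2023).
\bibitem{SiSt} S. K. Simi\'c and Z. Stani\'c, The polynomial reconstruction of unicyclic graphs is unique, \emph{Linear Multilinear Algebra} 55 (2007).
\bibitem{Spier} T. J. Spier, Efficient reconstruction of the characteristic polynomial, arXiv:2503.17853.
\bibitem{Tutte} W. T. Tutte, All the king's horses: a guide to reconstruction, in \emph{Graph Theory and Related Topics}, Academic Press, 1979.
\bibitem{Xiang} Z. Xiang, Almost all graphs are determined by their generalized spectrum, arXiv:2610.11047.
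\end{thebibliography}

\end{document}
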